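\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\Ni}{\operatorname{Ni}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\soc}{\operatorname{soc}}
\let\eps=\epsilon
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Braid Orbits in Frattini Covers]
{Braid Orbits in Frattini Covers and Strong Approximation for Groups of Lie Type}
\author{Claude}
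\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lifting invariant classifies the braid orbits on generating tuples of a finite group $G$, provided that each proper normal subgroup misses a number of entries depending only on $G/\Phi(G)$. When $G/\Phi(G)$ is simple of Lie type, this number depends only on the rank. As consequences, we find the components at all levels of a modular tower in this range, and we prove strong approximation for the braid action on relative $\SL_n$-character varieties of a sphere with at least $r_0(n)$ punctures.
\end{abstract}

\maketitle

\section{Introduction}

Fix a family $\bC=(C_1,\ldots,C_r)$ of conjugacy classes, not necessarily distinct, of a nontrivial finite group $G$. The braid group acts on $G^r$ through the moves $(x,y)\mapsto(xyx^{-1},x)$ on adjacent entries, and the pure braid group $P_r$ preserves the Nielsen class
$$\Ni(G,\bC)=\{(g_1,\ldots,g_r)\mid g_i\in C_i,\ \langle g_1,\ldots,g_r\rangle=G,\ g_1\cdots g_r=1\}.$$
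Its orbits correspond to the components of a Hurwitz space of $G$-covers of the line. See \cite{D} for a recent survey.

The basic invariant of an orbit is defined as follows. Let $U(G,\bC)$ be the group with generators $[x]$, for $x$ in the disjoint union of the $C_i$, and relations $[x][y]=[xyx^{-1}][x]$. There are natural maps $\pi:U(G,\bC)\to G$ and $\deg:U(G,\bC)\to\ZZ^r$. The {\it lifting invariant} of a tuple $g$ is $\lambda(g)=[g_1]\cdots[g_r]$. If the $C_i$ generate $G$, then by \cite{W} the group $\ker\pi\cap\ker\deg$ is naturally isomorphic to
$$H_2(G,\bC):=H_2(G,\ZZ)/\langle x\wedge y\mid x\in C_1\cup\cdots\cup C_r,\ xy=yx\rangle .$$
We call $(G,\bC)$ {\it stable} if $\lambda$ is a bijection from the set of $P_r$-orbits of generating tuples in $C_1\times\cdots\times C_r$ onto $\deg^{-1}(1,\ldots,1)$. If in addition $C_1\cdots C_r\subseteq G'$, then $\Ni(G,\bC)$ consists of exactly $|H_2(G,\bC)|$ orbits.

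The Conway--Parker theorem \cite{FV,W} asserts that the lifting invariant classifies the orbits when $G$ is fixed and every class is repeated sufficiently often. In two central problems, however, $r$ is fixed and the group grows, so that a bound which increases with $|G|$ gives no information. One is to find the components of Fried's modular towers \cite{Fr1,Fr2,BF}, where the group runs through the Frattini covers of a given group. The other is strong approximation for character varieties, where it runs through groups such as $\SL_n(\ZZ/m)$. We solve both problems when there are enough branch points.

Call $\bC$ {\it $N$-ample} if every proper normal subgroup of $G$ is disjoint from at least $N$ of the $C_i$. No class is required to occur twice.

\begin{theorem}\label{main1}
There is an absolute constant $c$ such that $(G,\bC)$ is stable whenever $\bC$ is $|G/\Phi(G)|^c$-ample.
\end{theorem}

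Let $p$ be a prime and let $\tilde G$ be the universal $p$-Frattini cover of $G$, with kernel $K_0$. Put $K_{k+1}=\Phi(K_k)$ and $G_k=\tilde G/K_k$. A class of $p'$-elements of $G$ lifts to a unique class of $p'$-elements of $G_k$, and level $k$ of the modular tower is the Hurwitz space of $(G_k,\bC)$. Put $A_k=K_k/[K_k,\tilde G]$. For $g\in\Ni(G_k,\bC)$, let $s_k(g)\in A_k$ be the product of the $p'$-lifts of the $g_i$ to $\tilde G/[K_k,\tilde G]$.

\begin{theorem}\label{tower}
Let $\bC$ be a $|G|^c$-ample family of classes of $p'$-elements with $C_1\cdots C_r\subseteq G'$, and let $\Theta$ be the $p'$-part of $H_2(G,\bC)$.

{\rm (i)} For every $k\ge0$, the components at level $k$ are in bijection with $\Theta\times A_k$, the second coordinate being $s_k$. The maps between levels are the identity on $\Theta$ and the natural maps on the $A_k$.

{\rm (ii)} A component at level $k$ lies under a component at level $k+j$ if and only if its invariant $s_k$ is a $p^j$th power in $A_k$.

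{\rm (iii)} The tower has exactly $|\Theta|$ projective systems of components.
\end{theorem}

Fried had singled out one such system, the Harbater--Mumford components, for suitable families closed under inversion \cite{Fr1}.

Guralnick and Tiep \cite[Theorem 2.5]{GT} proved that the only obstruction to lifting a tuple to a Frattini cover with kernel of odd order, prime to the orders of the entries, is the central one. They also showed that this is false for the prime $2$. Theorem \ref{main1} classifies the lifts, and in the ample range it removes the parity condition.

\begin{cor}\label{lift}
Let $G=X/F$ with $X$ finite and $F\le\Phi(X)$. Suppose that $g_1,\ldots,g_r$ generate $G$, have orders prime to $|F|$, and lie in a $|G|^c$-ample family of classes. If $X_i$ is the set of lifts of $g_i$ of order $|g_i|$, then $X_1\cdots X_r$ is a coset of $[F,X]$.
\end{cor}

Our second main result removes the dependence on the field for groups of Lie type. Rank will always mean the rank of the ambient algebraic group.

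\begin{theorem}\label{main2}
For every $\ell$ there is an integer $N(\ell)$ with the following property. Suppose that

{\rm (i)} $G/\Phi(G)$ is a direct product of simple groups of Lie type of rank at most $\ell$, no isomorphism type occurring more than $\ell$ times,

{\rm (ii)} each of the classes $C_1,\ldots,C_r$ generates $G$, and

{\rm (iii)} $r\ge N(\ell)$.\\
Then $(G,\bC)$ is stable.
\end{theorem}

For simple $G$, condition (ii) just says that the classes are nontrivial.

\begin{cor}\label{strong}
For every $n\ge2$ there is an integer $r_0(n)$ with the following property. Let $r\ge r_0(n)$, let $m>1$ be prime to $6$, and let $C_1,\ldots,C_r$ be classes of $\SL_n(\ZZ/m)$ which are non-scalar modulo each prime divisor of $m$. Then $\Ni(\SL_n(\ZZ/m),\bC)$ is nonempty, and $P_r$ is transitive on it.
\end{cor}

Passing to the limit for $p\ge5$, we see that every orbit is dense in the set of topologically generating tuples of $\SL_n(\ZZ_p)$ with product $1$ and given classes, non-scalar modulo $p$. We also determine the monodromy groups.

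\begin{theorem}\label{full}
Let $S$ be a simple group of Lie type of rank at most $\ell$, and let $O$ be a $P_r$-orbit of generating $r$-tuples of nontrivial elements of $S$. If $r$ is large enough in terms of $\ell$, then $P_r$ acts on the image of $O$ in $S^r/\Aut(S)$ as the alternating or symmetric group.
\end{theorem}

The closest earlier results of which we are aware are the following.
\begin{enumerate}
\item Strong approximation for $\SL_2$ has been studied for the Markoff surface by Bourgain, Gamburd and Sarnak \cite{BGS}, Chen \cite{Ch}, and Meiri and Puder \cite{MP}, and for the four-punctured sphere by Kingsbury-Neuschotz \cite{KN}.
\item Avni and Garion \cite{AG} proved that the automorphism group of a free group of sufficiently large rank is transitive on the generating tuples of any simple group of bounded Lie rank. Their moves multiply one entry by another, which braids cannot do.
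\item Roberts and Venkatesh \cite{RV} proved full monodromy for a fixed group when the multiplicities of the classes tend to infinity.
\end{enumerate}
We have not computed $N(\ell)$, and our methods say nothing about small values of $r$ such as $r=4$.

In \S2 we show that stability follows from a property that we call flexibility: any one entry of a tuple can be braided to any of its conjugates. In \S3 we lift flexibility to Frattini covers and prove Theorem \ref{main1}. Groups of Lie type are treated in \S4, by means of the product theorem of \cite{BGT,PS}. Theorems \ref{main2} and \ref{full} and Corollary \ref{strong} are proved in \S5, the only section that uses the classification of finite simple groups. The last section contains the applications to towers and some examples.

We write $x^y=y^{-1}xy$, and $\gamma_j$ denotes the $j$th term of the lower central series.

\section{Cancellation}

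A {\it letter} is an element of $G$ together with a color, where letters of the same color are required to be conjugate. A {\it word} $W$ is a finite sequence of letters. Its product is $\pi(W)$, and it is {\it generating} if $\langle W\rangle=G$. A {\it block} is a nonempty subword of consecutive letters. We write $W\sim W'$ if the words are related by braid moves, a letter keeping its color when it is conjugated. A tuple is a word with colors $1,\ldots,r$ in this order, and two tuples are equivalent precisely when they lie in one $P_r$-orbit.

The following facts will be used constantly.

\smallskip
(B1) Adjacent blocks can be interchanged so that either one is unchanged and the other is conjugated as a whole. Also $B\sim B^{\pi(B)}$, by the full twist.

(B2) Suppose that $K\lhd G$ and $\pi(B)\in KZ(G)$. Let $y$ lie in the subgroup generated by the letters outside $B$. By moving $B$ as a whole, we can replace it by $B^{y'}$ with $y'\equiv y$ modulo $K$, leaving the other letters unchanged modulo $K$. Indeed, when $B$ passes a letter $g$ we may choose whether or not it is conjugated by $g^{\pm1}$, and in both cases $g$ is unchanged modulo $K$.

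(B3) Put $\Sigma(W)=\{\pi(W_1)\mid W\sim W_1W_2\}$. This subset of $\langle W\rangle$ contains $1$ and all letters of all words equivalent to $W$. By (B1), $\Sigma(W)\Sigma(W')\subseteq\Sigma(WW')$.

(B4) If each of the sets $Y_1,\ldots,Y_j$ contains $1$ and generates a subgroup of order at least $j$, then $|Y_1\cdots Y_j|\ge j$. For a set $Y$ with $YY_i=Y$ is a union of cosets of $\langle Y_i\rangle$.

\smallskip
Let $\cC$ be a set of classes of $G$. We say that $(G,\cC)$ is {\it $M$-flexible} if every $M$-ample family of classes from $\cC$ has the following two properties.

\smallskip
(F1) Some subfamily with at most $M$ members has representatives generating $G$.

(F2) If $W$ is a generating word with these classes, and $a$ is any letter whose color occurs in $W$, then $W\sim W'a$ for some generating word $W'$.

\smallskip
We refer to (F2) as {\it extracting} $a$. It can be repeated as long as the remaining classes are $M$-ample. By (F1), a $jM$-ample family contains $j$ disjoint generating subfamilies of size at most $M$, and their union is $j$-ample.

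\begin{lemma}\label{criterion}
The conclusion of {\rm (F2)} holds for $W$ if $W$ is equivalent to a word with three disjoint blocks $B$ such that $\Sigma(B)=G$.
\end{lemma}

\begin{proof}
Take a letter of the color of $a$. Two of the blocks avoid it, so $W\sim xBB'R$, where $x$ has the color of $a$ and $\Sigma(B)=\Sigma(B')=G$. Write $B\sim B_1B_2$ with $\pi(xB_1)=1$. As $B'$ is generating, (B2) allows us to conjugate $xB_1$ so that $x$ becomes $a$. Now move $a$ unchanged to the right end.
\end{proof}

\begin{prop}\label{pigeon}
A group $G$ of order $n>1$ is $5n^4$-flexible for the set of all classes.
\end{prop}

\begin{proof}
For (F1), choose representatives one at a time. As long as they generate a proper subgroup $H$, some unused class is outside the core of $H$, and hence has an element outside $H$.

For (F2), move at most $n$ letters which generate $G$ to the left end, without changing them. Call a class frequent if it contains at least $4n^3$ of the other letters. By ampleness, the union $\Omega$ of the frequent classes generates $G$. Among $n^2$ letters there are $n$ with the same value, and these can be moved to the right to form a block with product $1$. We can therefore form $3n^2$ such blocks from each frequent class. By (B2) they can be conjugated independently. Arrange them in $3n$ consecutive rounds, each containing every element of $\Omega$. By (B3) and (B4), $n$ rounds form a block $B$ with $\Sigma(B)=G$, and Lemma \ref{criterion} applies.
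\end{proof}

\begin{lemma}\label{onto}
Let $(G,\cC)$ be $M$-flexible and let $\bC$ be an $M$-ample family from $\cC$. Then every element of $\deg^{-1}(1,\ldots,1)$ is the invariant of a generating tuple. In particular, every element of $C_1\cdots C_rG'$ is the product of such a tuple.
\end{lemma}

\begin{proof}
Generating tuples exist by (F1). If $a$ and $a'$ have the same color, we can extract $a$ and replace it by $a'$, which multiplies the invariant by $[a]^{-1}[a']$. These elements generate a normal subgroup of $U(G,\bC)$ with quotient $\ZZ^r$. This subgroup is both $\ker\deg$ and the derived subgroup, so $\pi$ maps it onto $G'$.
\end{proof}

\begin{theorem}\label{stable}
If $(G,\cC)$ is $M$-flexible and $\bC$ is a $25M^2$-ample family from $\cC$, then $(G,\bC)$ is stable.
\end{theorem}

We will add a long word to two tuples to make them equivalent, and then cancel it one letter at a time. Two ways of cancelling are compared through a third one disjoint from both, as in connectivity proofs for arc complexes; cf. \cite{Pu}. The point is to lose nothing at each step, and for this we need a finer equivalence relation.

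Assume the hypotheses of Theorem \ref{stable}, and use the colors $1,\ldots,r$. A {\it packet} is a generating word of length at most $M$ with distinct colors. A {\it packed word} is a sequence of {\it entries}, each of which is a letter or a packet. Braid moves can be applied to the entries, a packet acting through its product and being conjugated as a whole. We also allow a packet to be opened into its letters, and the reverse operation. Write $X\approx X'$ if $X$ and $X'$ are joined by such operations through packed words with at least four packets. The symbol $\sim$ continues to refer to the underlying words. Thus $X\approx X'$ implies $X\sim X'$. Conversely, any equivalence $\sim$ within a subword is allowed under $\approx$ if there are four packets outside that subword.

\begin{lemma}\label{cancel}
Let $V$ and $V'$ be packed words with five packets each, in which every color occurs. If $Va\approx V'a$ for a letter $a$, then $V\approx V'$.
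\end{lemma}

\begin{proof}
1) We may assume that all words in the chain from $Va$ to $V'a$ have four or five packets: keep only four selected packets closed, and close a replacement just before a selected one is opened. Let $X$ be a packed word with four or five packets and the same colors, with multiplicities, as $Va$. We will attach to $X$ a $\approx$-class which is constant along the chain.

Let $\kappa$ be the color of $a$. A {\it carrier} is an entry involving $\kappa$; there are at least two. A {\it reservoir} is a set of entries consisting of one packet and at most $5M^2$ letters, where these letters have distinct colors different from $\kappa$ and their classes are $5M$-ample. The colors occurring in the packets, in two given reservoirs and in one given letter, together with $\kappa$, number at most $17M^2$. So any packet can be completed to a reservoir with letters avoiding all these colors.

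Call a set of entries, or a packed word, {\it ready} if it contains a reservoir and a carrier. If $Z$ is ready, then $Z\sim Z_1a$ for some $Z_1$ with four packets: extract $a$, and then extract four packets in the colors of the reservoir.

\smallskip
2) Suppose that $Y$ is ready, that $Z_1$ and $Z_2$ each have at least four packets, and that $Z_1a\sim Z_2a$. We claim that $YZ_1\approx YZ_2$. Since $aZ_i\sim(Z_ia)^{a^{-1}}$, we have $aZ_1\sim aZ_2$. Write $Y\sim Y_1a$ as in 1). Then
$$YZ_1\approx Y_1aZ_1\approx Y_1aZ_2\approx YZ_2,$$
the packets being supplied by $Z_1$, $Y_1$ and $Z_2$ in turn.

\smallskip
3) For a set $I$ of entries, let $X_I$ be the corresponding subsequence. Let $X^I$ be the sequence of the remaining entries $x$, each replaced by $wxw^{-1}$, where $w$ is the product of the entries in $I$ to the left of $x$. Moving $I$ to the right transforms $X$ into $X^IX_I$. If $I\subseteq J$, then moving $J\setminus I$ to the right transforms $X^I$ into $X^J(X_J)^I$.

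Suppose that $I$ and its complement are ready. Write $X_I\sim Z_1a$, where $Z_1$ has at least four packets, and let $c(X,I)$ be the $\approx$-class of $X^IZ_1$. It is well defined by 2). If $I\subseteq J$ and the complement of $J$ is ready, then $X_J\sim(X_J)^IZ_1a$, whence $c(X,I)=c(X,J)$.

For a carrier $u$, put $c(X,u)=c(X,R\cup\{u\})$, where $R$ is a reservoir avoiding $u$ and some other carrier $v$. To see that the choice is immaterial, let $R',v'$ be another one, and take a reservoir $R''$ avoiding $u,v,v'$. The set $R\cup R''\cup\{u\}$ misses $v$ and contains at most three packets, so its complement is ready. Hence $R$ and $R''$ give the same class, and so do $R'$ and $R''$.

\smallskip
4) Consider a move $(x,y)\mapsto(xyx^{-1},x)$, or the opening of a packet $y$. If $u\ne y$, choose $I=R\cup\{u\}$ to avoid $y$. Then $X_I$ does not change, and $X^I$ is replaced by an equivalent word. Thus $c(X,u)$ does not change.

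Next we show that $c(X,u)=c(X,u')$ for two carriers, with $u$ to the left of $u'$. By moves which conjugate neither of them, we reach a word $YZZ'$ with $Z=Ru$ and $Z'=R'u'$, where $R$ and $R'$ are reservoirs. Write $Z\sim Z_1a$ and $Z'\sim Z_2a$ as in 1). Then $c(X,u')$ is the class of $YZZ_2\approx YZ_1aZ_2$. On the other hand, $c(X,u)$ is the class of
$$Y(Z')^{\pi(Z)^{-1}}Z_1\approx YZ_1(Z')^{a^{-1}}\approx YZ_1aZ_2 .$$
So $c(X):=c(X,u)$ is independent of $u$. At each step of the chain there is a carrier different from $y$, and therefore $c(Va)=c(V'a)$.

\smallskip
5) Finally, compute $c(Va)$ from the last letter and a reservoir $R$. As in 1), $V_R\sim Z_1$ for some $Z_1$ with four packets. Since $V^R$ also has four packets, $V\approx V^RV_R\approx V^RZ_1$. Thus $c(Va)$ is the class of $V$, and likewise $c(V'a)$ is the class of $V'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
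By Lemma \ref{onto}, we need only show that generating tuples $g,g'$ with the same invariant are equivalent. Extracting the same five packets from both, we get $g\sim PV$ and $g'\sim PV'$, where $P$ consists of five packets and $V,V'$ have the same image in $U(G,\bC)$.

In the monoid of words modulo $\sim$, the word $x\cdots x$ of length $|G|$ is central for each letter $x$. Let $\zeta$ be the product of these words over all letters. Inverting $\zeta$ gives a group, which is $U(G,\bC)$ by its presentation. Hence $V\zeta^j\sim V'\zeta^j$ for some $j$, and so $PV\zeta^j\approx PV'\zeta^j$. Repeated use of Lemma \ref{cancel} gives $PV\approx PV'$.
\end{proof}

In \cite{W}, equal classes receive the same color. This makes no difference here. If $C_i=C_j$, the quotient of the two generators attached to $x\in C_i$ is central, independent of $x$, and detected by $\deg$. In particular, for a stable pair the Hurwitz spaces with ordered and with unordered branch points have the same set of components.

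\section{Frattini Covers}

Let $F\le\Phi(X)$ be normal in $X$. Generation and ampleness can both be tested in $X/F$, so (F1) is inherited from $X/F$. To lift (F2), we first arrange blocks with prescribed products in the quotient.

\begin{lemma}\label{prescribe}
Let $(G,\cC)$ be $M$-flexible, with $|G:G'|\le e$, and let $h_0,\ldots,h_t\in G$. Let $W$ be a generating word whose classes lie in $\cC$ and are $(t+2)(M+e)M$-ample. Then $W\sim B_0\cdots B_tR$, where $R$ and all $B_j$ are generating, $\pi(B_j)=h_j$, and a given color of $W$ occurs in $B_0$.
\end{lemma}

\begin{proof}
Set aside a letter of the given color, and choose $(t+1)(M+e)$ disjoint generating subfamilies of size at most $M$ among the classes of the other letters. Assign $M$ of them to each $j$, and assign the letter set aside to $j=0$. By (B4) in $G/G'$, we can add some members of $e$ further subfamilies so that the classes assigned to $j$ have product $h_j$ modulo $G'$. Lemma \ref{onto} gives a generating word $B_j$ with these colors and product $h_j$. Extract the letters of $B_0\cdots B_t$ one at a time, and move the remaining word to the right.
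\end{proof}

The next statement is a form of Hensel's lemma.

\begin{lemma}\label{hensel}
Let $W=B_0\cdots B_tR$ be a word in a finite group $X$, with $R$ generating. Put $n_j=\pi(B_j)$, and let $L$ be the normal closure of $n_1,\ldots,n_t$. Assume that $L\le\Phi(X)$, and that either

{\rm (a)} $L$ is abelian and $n_0\in LZ(X)$, or

{\rm (b)} $n_0\in\Phi(L)$.\\
Then for every $y\in X$ we have $W\sim B_0^yW'$ with $W'$ generating.
\end{lemma}

\begin{proof}
1) We move each $B_j$ as a single letter. All our operations conjugate the $B_j$ and leave $R$ unchanged modulo $L$, so they preserve the hypotheses. By (B2) we can conjugate $B_0$ by an element of $yL$. We may therefore assume that $y\in L$.

In case (a), let $j\ge1$ and $w\in X$. Apply (B2) within $B_1\cdots B_tR$ to change the product of $B_j$ to $n_j^w$, and bring this block next to $B_0$. Replace $B_0$ by $B_0^{n_0^{-1}}$, and then conjugate the union of the two blocks by its product $n_0n_j^w$. Altogether $B_0$ is conjugated by $n_j^w$, and these elements generate $L$.

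\smallskip
2) Assume (b). Let $E$ be free on generators $\nu_0,\ldots,\nu_t$ and one further generator for each letter of $R$. Let $\varphi:E\to X$ send them to $n_0,\ldots,n_t$ and the letters of $R$, and let $\psi:E\to E$ be the retraction killing $\nu_0$. Let $\cP$ be the group of pure braids in which only the strand of $\nu_0$ moves, acting on $E$ by Artin's automorphisms. Then $\psi\beta=\psi$ for $\beta\in\cP$.

There is a unique $v_\beta\in E$, of exponent sum zero in $\nu_0$, with $\beta(\nu_0)=\nu_0^{v_\beta}$. The braid $\beta$, together with full twists of $B_0$, replaces $B_0$ by its conjugate under $\varphi(v_\beta)$. We have
$$v_{\alpha\beta}=v_\alpha\,\alpha(v_\beta).$$
Hence $\beta\mapsto\psi(v_\beta)$ is a homomorphism. It records the loop followed by the moving strand, so it maps onto $\psi(E)$.

Let $K$ be the normal closure of $\nu_0,\ldots,\nu_t$, and put $\cP_0=\{\beta\in\cP\mid v_\beta\in K\}$. Then $\varphi(K)=L$, and $\beta\mapsto\varphi\psi(v_\beta)$ maps $\cP_0$ onto $L$. An element $\beta\in\cP_0$ acts trivially on $E/K$. It also conjugates each $\nu_j$ by an element of $K$, since for $j\ge1$ the image under $\psi$ of the conjugating element centralizes $\nu_j$. Therefore $\cP_0$ acts trivially on $K/K'$.

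\smallskip
3) It follows that $\cP_0$ acts trivially on each $\gamma_i(K)/\gamma_{i+1}(K)$, and by \cite{FR} that $\gamma_i(K\rtimes\cP_0)=\gamma_i(K)\rtimes\gamma_i(\cP_0)$. Applying this to the homomorphism $\beta\mapsto(v_\beta,\beta)$, we get $v_\beta\in\gamma_i(K)$ for $\beta\in\gamma_i(\cP_0)$. Thus $\beta\mapsto\varphi(v_\beta)$ and $\beta\mapsto\varphi\psi(v_\beta)$ induce two homomorphisms
$$\gamma_i(\cP_0)\longrightarrow L_i:=\gamma_i(L)/\gamma_{i+1}(L),$$
of which the second is onto.

By (b), the maps $\varphi$ and $\varphi\psi$ from $K$ to $L$ agree modulo $\Phi(L)$. As $L$ is nilpotent and commutators of weight $i$ define a multilinear map from $L/L'$ to $L_i$, our two homomorphisms agree modulo $\Phi(L_i)$. So the first is onto as well. We can therefore conjugate $B_0$ by an element of any given coset of $\gamma_{i+1}(L)$ in $\gamma_i(L)$. Doing this for $i=1,2,\ldots$ in turn, we reach $B_0^y$.
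\end{proof}

\begin{theorem}\label{frattini}
Let $F\le\Phi(X)$ be central in $X$, or the normal closure in $X$ of $t$ elements, where $t\ge1$. Let $\cC$ be a set of classes of $X$, and suppose that $X/F$ is $M$-flexible for the image of $\cC$. If $|X:X'\Phi(F)|\le e$, then $(X,\cC)$ is $M'$-flexible, where $M'$ is bounded by an absolute polynomial in $M$, $t$ and $e$.
\end{theorem}

\begin{proof}
To verify (F2), it is enough to put a letter of the given color into a block $B_0$ which satisfies the conclusion of Lemma \ref{hensel}. We then conjugate this letter to $a$ and move it to the right end. If $F$ is central, Lemma \ref{prescribe} with $h_0=1$ and (B2) already do this.

Now let $F$ be the normal closure of $f_1,\ldots,f_t$, and let $F_1/\Phi(F)$ be the radical of the $\ZZ X$-module $F/\Phi(F)$. We treat $X/F_1$, $X/\Phi(F)$ and $X$ in turn. Each step replaces $M$ by $(t+2)(M+e)M$.

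\smallskip
1) Assume first that $F_1=1$, so that $F$ is a semisimple module. Apply Lemma \ref{prescribe} in $X/F$ with all $h_j=1$, and put $n_j=\pi(B_j)\in F$. Reordering the $B_j$ does not change their products. By (B2) applied to $B_0R$, we can change the product of $B_0$ to any conjugate $n_0^y$. By (B2) applied to $B_0B_j$, we can then change it to any $n_0^{y'}$. Since $\pi(B_0B_j)$ is preserved, the second operation multiplies $n_j$ by $n_0^y(n_0^{y'})^{-1}$. So if $N_0$ is the submodule generated by $n_0$, we can multiply $n_1,\ldots,n_t$ independently by arbitrary elements of $[N_0,X]$.

Work modulo $F\cap Z(X)$. There $[N_0,X]=N_0$, and the submodule generated by $n_0,\ldots,n_t$ can be generated by $t$ elements, being a quotient of $F$. By Gasch\"utz's lemma \cite{Ga} for modules, we can modify $n_1,\ldots,n_t$ by elements of $N_0$ so that they generate it. Now Lemma \ref{hensel}(a) applies.

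\smallskip
2) Next assume that $\Phi(F)=1$. Apply Lemma \ref{prescribe} in $X/F_1$ with $h_0=1$ and $h_j=f_jF_1$. Then $L=F$ by Nakayama's lemma, and Lemma \ref{hensel}(a) applies.

\smallskip
3) In general, apply Lemma \ref{prescribe} in $X/\Phi(F)$ with $h_0=1$ and $h_j=f_j\Phi(F)$. Then $L=F$ and $n_0\in\Phi(L)$, so Lemma \ref{hensel}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $F=\Phi(G)$ and $n=|G/F|$. Then $G$ is generated by $n$ elements, and so $F$ is generated by $n^2$ elements. Let $A=G/G'\Phi(F)$. The image of $F$ in $A$ has index at most $n$ and lies in $\Phi(A)$. It has squarefree exponent, so its order is at most $|A/\Phi(A)|\le n$. Hence we may take $t=e=n^2$ in Theorem \ref{frattini}. Combine this with Proposition \ref{pigeon} and Theorem \ref{stable}.
\end{proof}

\section{Groups of Lie Type}

The pigeonhole argument of Proposition \ref{pigeon} is not available when $r$ is bounded and the group is not. We replace it by a growth argument. The first tool enlarges the subgroups generated by blocks.

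\begin{lemma}\label{double}
Let $W$ be a word and $f$ a homomorphism from $\langle W\rangle$ onto $H$. Let $K\mapsto\overline K$ be a closure operator on the subgroups of $H$ which commutes with conjugation. For a block $B$, write $\overline B$ for the closure of $f(\langle B\rangle)$.

{\rm (i)} If $2k^2$ disjoint blocks of $W$ are given, then $W$ is equivalent to a word with $k$ disjoint blocks, each of the form $B$ with $\overline B\lhd H$, or $BB'$ with $\overline B\ne\overline{B'}$. Here $B$ and $B'$ are conjugates of given blocks.

{\rm (ii)} Suppose that sufficiently many disjoint blocks with nontrivial image are given, in terms of $k$ and $h$. Then $W$ is equivalent to a word with $k$ disjoint blocks $D$, each a product of at most $2^h$ conjugates of given blocks. Moreover, each $\overline D$ contains either a nontrivial normal subgroup of $H$, or a chain $K_0<\cdots<K_h$ of closed subgroups with $K_0$ conjugate to the closure of a given block.
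\end{lemma}

\begin{proof}
Make the blocks consecutive and divide them into $k$ runs of length $2k$. If each run contains two neighbors with different closures, we have (i). Otherwise $W\sim B_1\cdots B_{2k}R$, where all $B_i$ have the same closure $K$. We may assume that $K$ is not normal. Then some initial segment of $R$ has a product $w$ such that $f(w)$ does not normalize $K$. Move $B_{k+1}\cdots B_{2k}$ past this segment, conjugating it by $w$, and then back unchanged. We now have $k$ blocks with closure $K$ followed by $k$ blocks with closure $K^{f(w)}$. Move the middle pair to the left end without changing the others, and repeat. This proves (i), and (ii) follows by applying it $h$ times.
\end{proof}

Let $S$ be a simple group of Lie type of rank at most $\ell$, and let $\bG$ be the ambient simple algebraic group of adjoint type. For a Steinberg endomorphism $\tau$ such that $S_\tau=(\bG^\tau)'$ is simple, $\bG^\tau$ is almost simple, and its socle $S_\tau$ has index at most $d:=\ell+1$. We need the following known results, in which all constants depend only on $\ell$.

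\smallskip
(L1) There is a rational $\bG$-module $V$ of bounded dimension with the following properties. Call a finite subgroup $H$ {\it dense} if it has the same linear span as $\bG$ in $\End(V)$. If $H$ is dense, then $S_\tau\le H\le\bG^\tau$ for some $\tau$ with $S_\tau$ simple. Conversely, $S_\tau$ is dense if its order exceeds a constant. The first assertion is the theorem of Larsen and Pink \cite[Theorem 0.5]{LP}, which is put to similar use in \cite{AG}. For the second, see \cite[\S3]{LP} or \cite[\S5]{BGGT}.

(L2) There is $\eta>0$ such that each nontrivial complex irreducible character of $S_\tau$ has degree greater than $|S_\tau|^\eta$ \cite{LS}. So proper subgroups have index greater than $|S_\tau|^\eta$. Put $\theta=1-\eta/3$. By the argument of Gowers \cite{NP}, any three subsets of size at least $|S_\tau|^\theta$ have product $S_\tau$.

(L3) There is $\eps_0>0$ such that $|A^3|\ge\min(|A|^{1+\eps_0},|S_\tau|)$ for every generating set $A$ of $S_\tau$ \cite{PS,BGT}.

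\smallskip
We may enlarge $V$ so that it has a nontrivial irreducible direct summand $V_0$, of dimension $n$ say. A dense subgroup spans $\End(V_0)$, and $S$ acts faithfully on $\End(V_0)$ by conjugation. In particular, a dense subgroup has trivial centralizer in $S$.

\begin{lemma}\label{growth}
There are $\eps>0$ and $c_1$, depending only on $\ell$, with the following property. Let $y,z\ge c_1$, and let $Y_1,\ldots,Y_{3^j}$ be subsets of $S$ containing $1$. Suppose that $|Y_i|\ge y$ and that $\langle Y_i\rangle$ is dense of order at least $z^{1/\theta}$, for all $i$. Then
$$|Y_1\cdots Y_{3^j}|\ge\min(y^{(1+\eps)^j},z).$$
\end{lemma}

\begin{proof}
By induction it suffices to show that $|Y_1Y_2Y_3|\ge y^{1+\eps}$ when $y\le z$. Write $|Y_1Y_2Y_3|=Ky$. Each $Y_iY_k$ with $i<k$ lies in this set. Ruzsa's inequality $|AC||B|\le|AB^{-1}||BC|$, with $B=Y_1,Y_3^{-1},Y_3^{-1},Y_1$ in turn, gives
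$$|Y_3^{-1}Y_2|\le K^2y,\quad |Y_1Y_2^2|\le K^3y,\quad |Y_2Y_1^{-1}|\le K^2y,\quad |Y_2^3|\le K^5y.$$
Put $Z=Y_2\cup Y_2^{-1}$. By \cite[Lemma 3.4]{T}, $|Z^{6d}|\le(2K)^{c_2}y$ with $c_2$ depending only on $d$. The intersection of $Z^{2d}$ with the socle of $\langle Y_2\rangle$ generates the socle, by Schreier's lemma, and has at least $y/d$ elements. So (L3) yields
$$(2K)^{c_2}y\ge\min\bigl((y/d)^{1+\eps_0},\,y^{1/\theta}/d\bigr).$$
Hence $K\ge y^\eps$ for suitable $\eps$ and $c_1$.
\end{proof}

We record a well-known consequence.

\begin{cor}\label{width}
There is $l_0=l_0(\ell)$ such that any $l_0$ nontrivial classes of $S$ have product $S$.
\end{cor}

\begin{proof}
For $x_i\in C_i$, the set $C_ix_i^{-1}$ contains $1$, generates $S$, and has more than $|S|^\eta$ elements. The product of these sets is a translate of the product of the $C_i$. Use (B4) if $|S|$ is bounded, and Lemma \ref{growth} and (L2) otherwise.
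\end{proof}

In the rest of this section and in \S5, flexibility refers to the set of classes which generate the group. For such classes, being $M$-ample just means having at least $M$ members. The factor $G_1$ in the next statement is needed only for direct products.

\begin{prop}\label{lie}
Let $G_1$ be trivial or $M$-flexible, and let $k\ge1$. Let $W$ be a word in $G_1\times S$ such that $W$, and also the class of each of its letters, projects to a generating set of each factor. If the length of $W$ is large enough in terms of $\ell$, $M$ and $k$, then $W$ is equivalent to a word with $k$ disjoint blocks $B$ such that $\langle B\rangle$ projects onto $G_1$ and $\Sigma(B)$ projects onto $S$.
\end{prop}

As in the ``middle game'' of \cite{BGS}, we use a twist of large order to look for one of larger order.

\begin{proof}
A subscript $S$ denotes projection to $S$. A word is {\it full} if its projection to $G_1$ is generating. Fix $c_0\ge\max(d^2,c_1^{1/\theta})$ such that every $S_\tau$ of order at least $c_0$ is dense. Call a subgroup of $S$ {\it large} if it is dense and its socle has order at least $c_0$. Overgroups of large subgroups are large.

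By (F1) and (F2) for $G_1$, a long full word is equivalent to one with many disjoint full blocks of length at most $M$. If $|S|<c_0$, then Lemma \ref{double}(ii), with $\overline K=K$, gives many full blocks generating $S$, and (B4) completes the proof. So assume that $S$ is large.

\smallskip
1) Call a block $B$ {\it rich} if it is full, $\langle B\rangle_S$ is large, $|\Sigma_S(B)|\ge c_0$, and $\Sigma_S(B)$ spans $\End(V_0)$. A block containing a rich block is rich. We claim that there are $b=b(\ell,M)$ and a function $L(l)$, also depending only on $\ell$ and $M$, such that any full word $W_0$ of length at least $L(l)$, with $H=\langle W_0\rangle_S$ large, is equivalent to a word with $l$ disjoint rich blocks of length at most $b$. It is essential that $b$ does not depend on $l$.

For $K\le H$, put $\overline K=K$ if $|K|<dc_0$. Otherwise let $\overline K$ be the intersection of $H$ with the span of $K$ in $\End(V)$. Chains of closed subgroups have bounded length. If $\overline K$ contains a nontrivial normal subgroup of $H$, then it contains the dense group $\soc(H)$, and in either case $K$ is large. So Lemma \ref{double}(ii) gives as many full blocks of bounded length generating large subgroups as we wish.

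A product of $c_0+n^2$ such blocks is rich. The condition on the size follows from (B4). The span of $\Sigma_S$ grows with each new block until it is a right ideal containing $1$. This proves the claim.

\smallskip
2) Let $l$ be a constant, to be chosen in 3), and put $L=L(4l)$. A {\it cut} is an equivalence $W\sim W_1W_2$ in which each $W_i$ is full, has length at least $L$, and has $\langle W_i\rangle_S$ large. Cuts exist by 1). Let $T$ be the largest order of $\pi_S(W_1)$ for a cut, and put
$$\delta=1/(6bn^5+1),\qquad y=\max(c_0,T^\delta).$$
We claim that $W$ is equivalent to a word with $l$ disjoint rich blocks $D$ of length at most $3b$ such that $|\Sigma_S(D)|\ge y$.

Take a cut attaining $T$. By 1) we can write
$$W_1\sim R_1A_1\cdots A_{2l},\qquad W_2\sim B_{2l}\cdots B_1R_2,$$
where $A_i=A_i'A_i''$, and $A_i',A_i'',B_i$ are rich of length at most $b$. We may conjugate $W_1$ by any of the elements $t=\pi(W_1)^j$, $0\le j<T$. Moving pairs out of the middle, as in Lemma \ref{double}, we obtain conjugates of the $2l$ words $A_i^tB_i$ as disjoint blocks.

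Put $u=(T/2)^{1/(2n^5)}$. Say that $t$ is bad for $i$ if all the elements
$$(\pi_S(A_i')\alpha)^t\beta,\qquad \alpha\in\Sigma_S(A_i''),\ \beta\in\Sigma_S(B_i),$$
have order at most $u$. Elements of order at most $u$ have at most $u^{2n}$ different traces on $V_0$. As $\alpha$ and $\beta$ run through bases of $\End(V_0)$, the $n^4$ traces of the displayed elements determine the action of $t$ on $\End(V_0)$, and hence $j$. So at most $u^{2n^5}=T/2$ values of $t$ are bad for $i$. We can thus choose $t$ to be bad for at most $l$ indices.

For any other index, put $D=A_i^tB_i$. By (B3), $D\sim D_1D_2$, where $D_1$ contains $(A_i')^t$ and $\pi_S(D_1)$ has order greater than $u$. Since $\langle D_1\rangle_S$ has trivial centralizer, the full twists of $D_1$ give more than $u$ words equivalent to $D$ with distinct projections to $S$. All letters of these projections lie in $\Sigma_S(D)$, so $|\Sigma_S(D)|^{3b}>u$. As also $|\Sigma_S(D)|\ge c_0\ge2$, the claim follows.

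\smallskip
3) Choose $j$ with $\delta(1+\eps)^j>2n^3$, and put $z=y^{(1+\eps)^j}$. Then $z>T^{2n^3}$. The socle of each $\langle D\rangle_S$ has order at least $y/d\ge y^{1/2}$. Along a strictly increasing chain of large subgroups, the socle grows at least once in every $d$ steps. By (L2), the logarithm of its order is then multiplied by at least $1/(1-\eta)$.

Hence Lemma \ref{double}(ii), with $H=S$, $\overline K=K$ and $h$ bounded in terms of $\ell$ and $M$, gives rich blocks with $|\Sigma_S|\ge y$, each generating either $S$ or a subgroup of order at least $z^{1/\theta}$. By Lemma \ref{growth}, a product $B$ of $3^j$ of these satisfies
$$|\Sigma_S(B)|\ge\min(z,|S|^\theta).$$
Choose $l$ so large that we obtain $3k+3$ disjoint blocks $B$ of this kind. Their total length is bounded, so we may assume that $W$ has at least $2L$ further letters.

\smallskip
4) Let $B$ be one of these blocks and $B',B'',B'''$ three others. After replacing them by conjugates, we have
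$$W\sim R'B'\,B''B\,B'''R'',$$
where $R'$ and $R''$ have length at least $L$. For $\alpha\in\Sigma_S(B'')$ and $x\in\Sigma_S(B)$, the element $\pi_S(R'B')\alpha x$ comes from a cut, and so has order at most $T$. As $\alpha$ runs through a basis of $\End(V_0)$, the $n^2$ traces of these elements determine $x$. Thus $|\Sigma_S(B)|\le T^{2n^3}<z$.

By 3), we must have $|\Sigma_S(B)|\ge|S|^\theta$ for each of our blocks. By (L2), the product of three of them has $\Sigma_S=S$.
\end{proof}

\section{Direct Products}

\begin{prop}\label{few}
A direct product $G$ of $s$ simple groups of Lie type of rank at most $\ell$ is $M$-flexible for some $M=M(\ell,s)$.
\end{prop}

\begin{proof}
By Corollary \ref{width}, any $l_0$ generating classes have product $G$. Since $G$ is generated by $2s$ elements, (F1) follows. For $s=1$, (F2) follows from Proposition \ref{lie} and Lemma \ref{criterion}.

Now let $G=G_1\times S$ with both factors $M$-flexible, and let $W$ be a long generating word. Proposition \ref{lie} gives many blocks whose subgroups project onto both factors. A proper subgroup with this property is the graph of an epimorphism $G_1\to S$, so it is maximal and not normal. Lemma \ref{double}(i) therefore gives many generating blocks. Joining them, we may assume that each has length at least $M+l_0$. By Lemma \ref{criterion}, it suffices to show that $\Sigma(B)=G$ for a product $B$ of $2l_0+2$ such blocks.

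From each block we can extract $l_0$ letters whose product has any prescribed projection to $G_1$. Thus $\Sigma$ of the first block projects onto $G_1$, and from the next $2l_0$ blocks we obtain blocks $D_j$ with $\pi(D_j)\in S$. Let $R$ be the last block.

Suppose that $l_0$ of the $D_j$ have product $1$. By (B2) we can conjugate them independently, so that the product of their first letters is any element of $G$.

Otherwise we may assume that $D_1,\ldots,D_{l_0}$ have nontrivial products. Regard them as single letters, bring them next to $R$, and apply (F2) for $S$ to the projection of $D_1\cdots D_{l_0}R$. This replaces their products by arbitrary conjugates, so $\Sigma(D_1\cdots D_{l_0}R)\supseteq S$. Together with the first block, this gives $\Sigma(B)=G$.
\end{proof}

If $G$ is a direct product of perfect groups, then $H_2(G,\bC)$ is the product of the corresponding groups for the factors, by the K\"unneth formula. So two tuples have the same lifting invariant if all their projections do. The passage from powers of $S$ to multiple transitivity in the next proof follows \cite{DT,RV}.

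\begin{proof}[Proof of Theorem \ref{full}]
Let $A$ be the stabilizer of $O$ in $\Aut(S)$. It acts freely on $O$ and commutes with $P_r$, and $\bar O=O/A$ is the image in question. By (F2), $r-M$ entries of a tuple in $O$ can be prescribed within their classes. Hence $|\bar O|\ge|S|^{\eta(r-M)-2}$, which tends to infinity with $r$, uniformly in $S$.

Let $O^{(k)}$ be the set of $k$-tuples of points of $O$ with distinct images in $\bar O$. By P.~Hall's lemma, these are generating $r$-tuples of $S^k$, and they all have the same classes and invariant. By Proposition \ref{few} and Theorem \ref{stable}, $P_r$ is transitive on $O^{(k)}$ if $r$ is large in terms of $\ell$ and $k$. In particular it is $6$-transitive on $\bar O$, and so it induces at least $\Alt(\bar O)$ \cite{Ca}.
\end{proof}

Alternating monodromy lets us combine arbitrarily many factors, as Meiri and Puder \cite{MP} did for Markoff triples.

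\begin{prop}\label{many}
Let $G$ be a direct product of simple groups of Lie type of rank at most $\ell$, no isomorphism type occurring more than $\ell$ times. Then $G$ is $M$-flexible for some $M=M(\ell)$.
\end{prop}

\begin{proof}
1) The group $G$ is generated by $2\ell$ elements, so (F1) follows from Corollary \ref{width}. Let $g$ be a generating $r$-tuple, with $r$ large in terms of $\ell$. Identify two simple factors if some isomorphism between them matches the orbits of the two projections of $g$. Then $g$ is a point of $\prod_\alpha O_\alpha^{(k_\alpha)}$, where $k_\alpha\le\ell$, $O_\alpha$ is an orbit for a simple group $S_\alpha$, and no isomorphism carries $O_\alpha$ to $O_\beta$ for $\alpha\ne\beta$. We claim that $P_r$ is transitive on this product.

Let $\alpha\ne\beta$. Every point of $O_\alpha\times O_\beta$ generates $S_\alpha\times S_\beta$, so $P_r$ is transitive on this set, by Proposition \ref{few} and Theorem \ref{stable}. If the kernel of the action on $\bar O_\beta$ were trivial on $\bar O_\alpha$, then the two actions would be equivalent, by Theorem \ref{full} and since their degrees exceed $6$. This contradicts transitivity. So that kernel induces at least $\Alt(\bar O_\alpha)$.

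The same is true of the kernel $K_\beta$ of the action on $O_\beta$. Indeed, the quotient of the two kernels embeds in a power of $\Aut(S_\beta)$, whose alternating sections have degree bounded in terms of $\ell$. Taking iterated commutators, we see that the normal subgroup $K=\bigcap_{\beta\ne\alpha}K_\beta$ induces at least $\Alt(\bar O_\alpha)$.

Call two points of $O_\alpha^{(k_\alpha)}$ disjoint if together they form a point of $O_\alpha^{(2k_\alpha)}$. Some disjoint pair lies in one $K$-orbit. As $P_r$ is transitive on disjoint pairs, they all do. Any two points are both disjoint from a third, so $K$ is transitive on $O_\alpha^{(k_\alpha)}$. This proves the claim.

\smallskip
2) Write $G$ as the product of its isotypic components. By 1), the orbit of $g$ is the product of the orbits of its projections to these components. Apply (F2) in each of them, by Proposition \ref{few}, and put the colors in the same order each time. A subgroup which projects onto every isotypic component is $G$, so (F2) holds in $G$.
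\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Write $G/\Phi(G)=\prod S_i$. The group $G$ is perfect. Let $X$ be its universal central extension, and let $\hat S=\prod\hat S_i$ be that of $\prod S_i$. Then $X$ maps onto $\hat S$, with kernel $F\le\Phi(X)$. By Proposition \ref{many} and the central case of Theorem \ref{frattini}, $\hat S$ is $M$-flexible with $M$ bounded in terms of $\ell$.

Let $V$ be a finite irreducible $\hat S$-module. By \cite[Theorem B]{GKKL}, $\dim H^2\le17.5\dim V$ for any module $V$ of a quasisimple group. The same bound holds for $\hat S$, by extending scalars and applying the K\"unneth formula. For a trivial tensor factor has $H^1=H^2=0$, while a nontrivial one $V_i$ has $H^0=0$ and $\dim H^1\le\dim V_i$.

Since $F\le\Phi(X)$, the natural map $\Hom_X(F,V)\to H^2(\hat S,V)$ is injective. So the largest semisimple quotient of $F/\Phi(F)$ is generated by $18$ elements as a module, and $F$ is the normal closure of $18$ elements. Apply Theorem \ref{frattini} with $t=18$ and $e=1$. Flexibility passes from $X$ to $G$, because every lift of a generating word is generating. Now apply Theorem \ref{stable}.
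\end{proof}

\begin{proof}[Proof of Corollary \ref{strong}]
For $p\ge5$, the group $\SL_n(\ZZ/p^k)$ is a Frattini cover of $\PSL_n(p)$ \cite[IV.3.4]{Se}, and its Schur multiplier is trivial \cite{Be,St1,St2}. So $G=\SL_n(\ZZ/m)$ is perfect, $H_2(G,\ZZ)=0$, and $G/\Phi(G)=\prod_{p\mid m}\PSL_n(p)$. Each $C_i$ generates $G$, and Theorem \ref{main2} applies.
\end{proof}

\section{Modular Towers}

\begin{proof}[Proof of Theorem \ref{tower}]
We have $G_k/\Phi(G_k)=G/\Phi(G)$, so Theorem \ref{main1} applies at every level. The components at level $k$ therefore form a torsor $\Lambda_k$ under $H_2(G_k,\bC)$, compatibly with the maps between levels.

The order of $x\wedge y$ divides that of $x$. Hence the $p$-part of $H_2(G_k,\bC)$ is $H_2(G_k,\ZZ_p)$. The group $\tilde G$ has free pro-$p$ Sylow subgroups and is generated by $p'$-elements, so $H_2(\tilde G,\ZZ_p)=H_1(\tilde G,\ZZ_p)=0$. The five-term exact sequence now gives $H_2(G_k,\ZZ_p)\cong A_k$.

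Sending $[x]$ to the $p'$-lift of $x$ defines an epimorphism $U(G_k,\bC)\to\tilde G/[K_k,\tilde G]$ which takes $\lambda$ to $s_k$. Since $A_k$ lies in the derived subgroup of the target, $H_2(G_k,\bC)$ maps onto $A_k$. Comparing orders, we see that its $p$-part maps isomorphically.

The kernel of $G_k\to G$ is a $p$-group. So this map is an isomorphism on the $p'$-part of $H_2$, and it is surjective on centralizers of $p'$-elements. Thus the $p'$-part of $H_2(G_k,\bC)$ maps isomorphically onto $\Theta$. Identify the quotient of $\Lambda_0$ by the $p$-part of $H_2(G,\bC)$ with $\Theta$. The resulting maps $\Lambda_k\to\Theta\times A_k$ are bijections, which proves (i).

The image of $K_{k+j}$ in $A_k$ is the $j$th iterated Frattini subgroup, that is, the group of $p^j$th powers. This gives (ii). It also shows that the inverse limit of the $A_k$ is trivial, whence (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{lift}]
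By the Schur--Zassenhaus theorem, $X_i$ is a single $F$-class. Let $D_i$ be the class of $X$ containing it, and put $\mathbf D=(D_1,\ldots,D_r)$. Both $(X,\mathbf D)$ and $(G,\bC)$ are stable. So any element of $U(X,\mathbf D)$ above $\lambda(g)$ is the invariant of a tuple whose image lies in the orbit of $g$, and hence of a lift of $g$. It follows that $X_1\cdots X_r$ is a coset of $\pi(J)$, where $J$ is the kernel of $U(X,\mathbf D)\to U(G,\bC)$. From the presentations, $J$ is the normal closure of the elements $[x]^{-1}[x^f]$ with $x\in D_i$ and $f\in F$. As the $D_i$ generate $X$, we get $\pi(J)=[F,X]$.
\end{proof}

We finish with examples concerning the hypotheses.

\begin{example}
By \cite[Proposition 6.1]{GT}, the conclusion of Corollary \ref{lift} fails for certain triples when $F$ is an extraspecial $2$-group. Appending trivial entries, we see that ampleness cannot be replaced in Theorem \ref{main1} by a lower bound on $r$ alone.
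\end{example}

\begin{example}
Fewer than $n$ transvections never generate $\SL_n(q)$, and the number of generators of $S^k$ tends to infinity with $k$. So the bound in Theorem \ref{main2} must depend both on the rank and on the multiplicities of the simple factors.
\end{example}

\end{document}
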